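\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Finiteness for Hodge structures of type $(n,0,n)$\\ on surfaces with maximal Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\Qbar{\overline{\Q}}
\def\O{\mathcal{O}}
\def\cB{\mathcal{B}}
\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\h{\mathfrak{h}}
\def\s{\mathfrak{s}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\disc}{disc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
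\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle

Shioda and Inose classified the complex K3 surfaces of Picard number 20 \cite{SI}, and Shafarevich showed that only finitely many of them can be defined over number fields of a given degree \cite{Shafarevich}. Both results rest on complex multiplication (CM). More generally, let $X$ be a smooth complex projective surface with {\it maximal Picard number}, $\rho(X)=h^{1,1}(X)$. The transcendental part of $H^2(X,\Q)$ is then a Hodge structure of type $(n,0,n)$, where $n=p_g(X)$. It is of CM type when $n=1$. Beauville and Totaro considered whether this persists for $n\geq 2$ \cite[section 7]{Beauville}, \cite{Totaro}. Totaro explained that the Hodge conjecture predicts exceptions, such as the Hodge structure of the newform of weight 3 and level 9. He also pointed out how little is understood about the countable set of Hodge structures of this type that come from geometry.

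In this paper, we show that the exceptions are sporadic. {\it Up to isomorphism, all but finitely many of the simple Hodge structures that occur in $H^2$ of surfaces with maximal Picard number and given geometric genus are of CM type} (Theorem \ref{cm}).

The reason is a theorem of Andr\'e-Oort type. {\it In any smooth projective family, the fibers with maximal Picard number can be Zariski dense only if the variation of Hodge structure on $H^2$ is of Shimura type} (Theorem \ref{ao}). Nothing is assumed about the dimension of the base or of the fibers, the monodromy, or the existence of degenerations. For example, the surfaces of degree at least 5 in $\P^3$ with maximal Picard number are not Zariski dense. We also extend Shafarevich's theorem to all families: the discriminant of a fiber with maximal Picard number is bounded by a power of the degree of its field of definition (Theorem \ref{shaf}).

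Theorem \ref{ao} is of the kind predicted by Klingler's Zilber-Pink conjecture for variations of Hodge structure \cite{Klingler}. For $h^{2,0}=1$ it follows from the Andr\'e-Oort conjecture for Shimura varieties, now a theorem \cite{PST}. For general period domains, Chen and Baldi-Klingler-Ullmo proved the geometric parts of Klingler's conjectures, which concern loci of positive period dimension \cite{Chen, BKU, BKUNL}. The fibers we study give isolated points of the period image. The difficulty with such points is to show that they have many Galois conjugates. The usual lower bounds come from class groups or from isogeny estimates for abelian varieties, as in Orr-Skorobogatov's extension of Shafarevich's theorem to K3 surfaces of CM type \cite{OS}. Neither is available here. Indeed, Totaro showed that a Hodge structure of type $(n,0,n)$ which is not of CM type lies outside the tensor category generated by abelian varieties \cite[Corollary 4.2]{Totaro}.

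Our substitute is a ramification theorem (Theorem \ref{ram}). It says roughly that the field of moduli of the Hodge structure, and the Galois representation on it, are unramified at all large primes not dividing the discriminant. For elliptic curves with complex multiplication, this is part of class field theory. We derive it from Griffiths transversality and the zero in the Hodge numbers $(n,0,n)$. The proof uses crystalline Chern classes, as in Berthelot-Ogus and Maulik-Poonen \cite{BO, MP}. An effective Chebotarev theorem then supplies a small Frobenius element, which bounds the discriminant. This step is in the spirit of Edixhoven's work on the Andr\'e-Oort conjecture \cite{Edixhoven}, and it needs no bound on heights. We conclude by the method of Pila and Zannier \cite{PZ}.

One input is very recent: Dedekind zeta functions have a common zero-free half-plane (Theorem \ref{zeta}). This weak form of the generalized Riemann hypothesis was proved in preprints of 2026. It enters only through Lemma \ref{cheb}, on which the three theorems above depend. Sections \ref{models}, \ref{ramification} and \ref{counting} are independent of it. We do not solve Totaro's problem of proving that some particular Hodge structure of type $(n,0,n)$ from geometry is not of CM type.

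\section{Notation}
\label{notation}

We write $\Qbar$ for the algebraic closure of $\Q$ in $\C$, and $G_k=\Gal(\Qbar/k)$. The letters $c$ and $\kappa$ denote positive constants which depend only on the family under discussion, and which may change from line to line.

A {\it variation} means a polarized variation $(V,Q)$ of torsion-free $\Z$-Hodge structure of weight 2, with Hodge numbers $(n,h,n)$, on a smooth connected quasi-projective complex variety $B$. Its Hodge filtration satisfies $F^1=(F^2)^{\perp}$. For $x\in B$, let
$$N_x=V_x\cap V_x^{1,1},\qquad T_x=N_x^{\perp}\subset V_x.$$
Let $C_x$ be the Weil operator, which is $1$ on $V_x^{1,1}$ and $-1$ on $V_x^{2,0}\oplus V_x^{0,2}$. We call $x$ {\it maximal} if $N_x$ has rank $h$, or equivalently if $C_x$ is rational. In that case we set
$$m(x)=m_V(x)=[V_x:N_x\oplus T_x].$$
This index lies between the denominator of the projector $(1+C_x)/2$ and a fixed power of that denominator. Hence a maximal point for $V$ is maximal for every subvariation $U$, and $m_U(x)\leq c\,m_V(x)^{\kappa}$.

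A {\it family} means a smooth projective morphism $f\colon X\to B$ with geometrically connected fibers. Its {\it transcendental part} is the smallest saturated subvariation $V$ of $R^2f_*\Z/\text{torsion}$ whose complexification contains $H^{2,0}$. It is primitive for every relatively ample class $\eta$, and it is unchanged by birational modification of the fibers. We polarize it by cup product with a power of $\eta$. The orthogonal complement of $V$ is spanned by divisor classes. By the Lefschetz $(1,1)$ theorem, $X_x$ has maximal Picard number if and only if $x$ is maximal for $V$, and $T_x$ is the transcendental lattice of $X_x$. In \'etale cohomology we always twist by $\Z_l(1)$, so that the Hodge-Tate weights are $-1,0,1$.

A variation has {\it level 3} if $V/3V$ is constant. This holds after a finite \'etale cover. We will often use that an automorphism of a lattice which has finite order and is trivial modulo 3 is the identity. It applies in particular to Hodge isometries of $V_x$.

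Let $\Iso(V)$ be the space of triples $(x,y,u)$ with $u\colon V_x\to V_y$ a Hodge isometry. By Cattani-Deligne-Kaplan, the locus of integral Hodge classes of bounded norm in a polarized variation is an algebraic variety, finite over the base \cite{CDK}. So $\Iso(V)$ is an algebraic variety, finite over $B\times B$.

Let $H$ be the identity component of the Zariski closure of the monodromy group, and $\h$ its Lie algebra. By Deligne and Andr\'e, $H$ is a semisimple $\Q$-group, normal in the generic Mumford-Tate group \cite{Andre}. Thus $\h$ and its ideals are sub-Hodge structures of $\End(V_{x,\Q})$ for every $x$. For any such sub-Hodge structure, a superscript $j$ denotes the part of type $(j,-j)$, where $|j|\leq 2$. No $\Q$-simple ideal $\s$ of $\h$ is compact, because the monodromy is discrete. Equivalently, $\s^{-1}\neq 0$.

The period map on the universal cover of $B$ takes values in a single $H(\R)^+$-orbit $D$. This orbit is open in an $H(\C)$-orbit $\check D$, with tangent space $\h^{-1}\oplus\h^{-2}$. The derivative of the period map has as image an abelian subspace of $\h^{-1}$. We say that $V$ is {\it of Shimura type} if the image of the period map contains a nonempty open subset of $D$. Then $\h^{-2}=0$, and $D$ is a Hermitian symmetric domain, possibly a point.

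\begin{lemma}
\label{horizontal}
If the derivative of the period map has image $\h^{-1}$ at some point, then $V$ is of Shimura type.
\end{lemma}

\begin{proof}
By homogeneity, $\h^{-1}$ and its conjugate $\h^1$ are abelian at every point. The flat connection on $\h_{\C}$ is the sum of a connection which preserves the grading and of brackets with 1-forms with values in $\h^{-1}$ and $\h^1$. It therefore preserves $\h^{-1}\oplus\h^0\oplus\h^1$. So this subspace is invariant under monodromy, and is an ideal. The complementary ideal is semisimple and concentrated in degrees $\pm2$, hence zero. Thus $\h^{-2}=0$, and the period map is a submersion to $D$ at the given point.
\end{proof}

The following theorem is due to Cureton and Thorner, with $\theta=31/32$; see also Liu \cite{CT, Liu}. It extends OpenAI's theorem for Dirichlet $L$-functions and for Hecke $L$-functions over $\Q(\sqrt{-3})$ \cite{OpenAI}.

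\begin{theorem}
\label{zeta}
There is an absolute constant $\theta$, with $1/2\leq\theta<1$, such that the Dedekind zeta function of every number field has no zeros with real part greater than $\theta$.
\end{theorem}

\section{Models}
\label{models}

We will need to work with a summand of $H^2$, over a base on which that summand varies in every direction. This section records the arithmetic properties that we can arrange for it.

\begin{definition}
A {\it model} over a number field $k\subset\C$ consists of the following data. First, there is a weakly semistable morphism $\overline{f}\colon\overline{X}\to\overline{B}$ of projective $k$-varieties, in the sense of Abramovich-Karu \cite[Definition 0.1]{AK}. The base is smooth, geometrically connected and of positive dimension. The morphism is flat and toroidal, with reduced fibers and no horizontal boundary. It restricts to a family $f\colon X\to B$ over the complement of a divisor with simple normal crossings. Second, there are a saturated subvariation $W$ of the transcendental part of $f$, with Hodge numbers $(n,h,n)$, and a dense open $k$-subvariety $B^{\circ}\subset B$. We require:

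(i) The de Rham bundle $\cW$ and the $l$-adic sheaves $W_l=W\otimes\Z_l$ are defined over $k$, as subobjects of the cohomology of $f$. The sheaf $W_3/3W_3$ is constant over $k$.

(ii) The period map of $W$ is an immersion on $B^{\circ}$. For $x\in B^{\circ}(\Qbar)$, the Hodge-Tate weights $-1,0,1$ of $W_{3,x}$ have multiplicities $n,h,n$.

(iii) At the closed points of some dense open subscheme of an integral model of $B$, the characteristic polynomial of Frobenius on $W_l$ has rational coefficients and is independent of $l$, for $l$ different from the residue characteristic.
\end{definition}

\begin{lemma}
\label{reduce}
Let $f_1\colon X_1\to B_1$ be a family over $\Qbar$ with smooth connected base, such that $R^2f_{1*}\Z/\text{\rm torsion}$ has level 3. Let $V$ be its transcendental part. Let $U\subset V$ be a saturated subvariation with nonconstant period map, whose de Rham bundle is defined over $\Qbar$.

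After shrinking $B_1$, there are a smooth surjection $g\colon B_1\to B_2$ over $\Qbar$ and variations $U_2\subset W_2$ on $B_2$ with $g^*U_2=U$ and $g^*W_2\subset V$, such that the period map of $U_2$ is an immersion. Moreover, there are a model $(B,B^{\circ},W)$ and a finite \'etale map $B^{\circ}\to B_2$ over $\Qbar$ along which $W_2$ pulls back to $W$.
\end{lemma}

\begin{proof}
On a dense open subset, the kernel of the Kodaira-Spencer map of $U$ is a foliation defined over $\Qbar$. Its leaves are the connected components of the fibers of the period map. Since $\Iso(U)$ is algebraic, the general leaves are the fibers of a rational map $g$. The function field of the target is the field of first integrals of the foliation, so $g$ is defined over $\Qbar$. After shrinking, $g$ is smooth with connected fibers and has a smooth compactification over $B_2$ whose boundary has relative normal crossings.

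Let $W_2=g_*V$. This is a variation, by the theorem of the fixed part. The monodromy of $U$ on a fiber of $g$ is finite, hence trivial. So $U$ descends to a subvariation $U_2\subset W_2$, with immersive period map.

For the same reason, the orthogonal complement of $V$ is constant. Over a large enough number field $k$ it is spanned by Galois-invariant divisor classes. Hence the de Rham and $l$-adic realizations of $V$ are defined over $k$. The same holds for $g^*W_2$, which is spanned by the sections that are flat along the fibers of $g$. This gives (i), after enlarging $k$.

It suffices to check the remaining properties for $g_*R^2f_{1*}\Q_l(1)$, which differs from $W_{2}\otimes\Q_l$ by a constant summand. Its stalk at $b=g(x)$ is the image of $H^2(Z)\to H^2(X_{1,x})$, where $Z$ is a smooth compactification of $(gf_1)^{-1}(b)$ \cite[Th\'eor\`eme 4.1.1]{HodgeII}. The Hodge-Tate decomposition is functorial, and (ii) follows.

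For (iii), spread out $f_1$ and the compactification of $g$. The sheaf $R^2f_{1*}\Q_l(1)$ is tame along the boundary, so its direct image under $g$ is lisse and commutes with base change \cite[XIII]{SGA1}. On the fiber over a closed point $b$, of dimension $r$ say, the sheaf is pure of weight 0 and hence geometrically semisimple. Its invariants are therefore isomorphic to $H^{2r}_c(r)$. The group $H^{2r}_c$ has weight $2r$, and the other groups $H^i_c$ have smaller weights \cite{WeilII}. So the Frobenius eigenvalues on the invariants can be read off from the poles of largest weight of the $L$-function of the fiber. That $L$-function is in $\Q(t)$ and is independent of $l$.

Finally, restrict the family to a subvariety of $B_1$ which is generically finite and dominant over $B_2$. By weak semistable reduction, a compactification of it becomes weakly semistable after an alteration of the base and a modification of the total space \cite[Theorem 0.3]{AK}. The modification does not change the transcendental part. Pull back $W_2$, shrink $B_2$, and let $B^{\circ}$ be its inverse image.
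\end{proof}

\section{Ramification}
\label{ramification}

Fix a model. If $x$ is a maximal point, then so is each conjugate of $x$ under $\Aut(\C/k)$, with the same index $m$. Indeed, $N_x$ is the group of divisor classes that lie in $W_{l,x}$, and $m(x)$ can be computed from the $l$-adic lattices. If $x$ is algebraic, then $G_{k(x)}$ acts on $N_x$ through a finite quotient and trivially modulo 3. So it acts trivially on $N_x$.

\begin{theorem}
\label{ram}
There is a constant $c$ with the following property. Let $x\in B(\Qbar)$ be maximal, and let $p>c[k(x):k]$ be a prime not dividing $m(x)$. Let $\sigma\in G_k$ belong to an inertia group above $p$. Then the map $\sigma\colon W_{3,x}\to W_{3,\sigma x}$ is induced by a Hodge isometry $W_x\to W_{\sigma x}$.
\end{theorem}

If $x$ has good reduction and the Kodaira-Spencer map is injective modulo $p$, this comes down to the fact that the Noether-Lefschetz locus is unramified over $\Z_p$. But the primes at which these two conditions fail depend on the height of $x$, which we do not control. Lemmas \ref{integral} and \ref{chords} deal with the two kinds of failure.

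The logarithmic de Rham cohomology sheaves of $\overline{f}$ are locally free, and they are Deligne's canonical extensions, with nilpotent residues \cite[sections 6--7]{IKN}. The canonical extension of $\cW$, which we again call $\cW$, is a flat direct summand of the second one. The form $Q$ is perfect on it, and the Hodge filtration extends to it by subbundles \cite{Schmid}. Spread all this out over $\O_k[1/S]$, for a sufficiently divisible integer $S$. We get a log smooth saturated morphism $\overline{\cX}\to\overline{\cB}$ whose log de Rham cohomology is locally free and commutes with base change. We will enlarge $S$ and $c$ finitely many times, independently of $x$, keeping $p\nmid 3S$.

Fix $x$ and $p$ as in the theorem, and a place of $\Qbar$ above $p$. Let $\O_0$ be the ring of Witt vectors of $\overline{\mathbf{F}}_p$, with fraction field $K_0$, and let $K=K_0(x)$. Its degree $e$ is at most $[k(x):k]$, hence less than $p$. So $K=K_0(\pi)$ with $\pi^e=p$. The point $x$ extends to an $\O_K$-point of $\overline{\cB}$, with reduction $\overline{x}$.

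Choose formal coordinates $t_i$ over $\O_0$ at $\overline{x}$ such that the boundary components through $\overline{x}$ are $\{t_i=0\}$ for $i\in I$. Write each $t_i(x)$ as a polynomial in $\pi$ over $\O_0$ without constant term. For $i\in I$, take this polynomial to be $\pi^{a_i}$ times a polynomial with unit constant term, where $a_i>0$. Replacing $\pi$ by a variable $t$ gives a point $\widetilde{x}$ with values in $\O_0[[t]]$, compatible with log structures.

Let $P$ be the $p$-adic completion of the ring $\O_0[t,t^{ej}/j!:j\geq1]$. This is the completed divided power envelope of the ideal $(t^e-p)$, and it contains $\O_0[[t]]$. Its elements converge on the disc $|t|\leq|\pi|$, where their values are congruent to their constant terms modulo the maximal ideal.

\begin{lemma}
\label{chern}
There are flat sections $\gamma_1,\ldots,\gamma_h$ of $\widetilde{x}^*\cW\otimes P$ whose values at $t=\pi$ lie in $F^1(x)$ and have Gram determinant a unit. In particular, these values span a complement to the lattice $F^2(x)$ in the lattice $F^1(x)$.
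\end{lemma}

\begin{proof}
Let $\lambda_1,\ldots,\lambda_h$ be a basis of $N_x$. Its Gram determinant divides $m(x)^2\disc(W)$, so it is prime to $p$.

A fixed multiple of each $\lambda_j$ is the class of a line bundle defined over $K$. To see this, first multiply by the order of the torsion in $H^2(X_x,\Z)$, to get a Galois-invariant element $\lambda$ of the N\'eron-Severi group. Since $\lambda$ is primitive, intersecting with a power of $\eta$ gives a Galois-equivariant map $\Pic^{\lambda}\to\Alb$. Its fibers are torsors under the kernel of the corresponding isogeny $\Pic^0\to\Alb$, whose degree is independent of $x$. The sum of the points in the fiber over 0 is a Galois-invariant point of the Picard scheme. It comes from a line bundle, because the Brauer group of $K$ is zero. We can assume that $p$ does not divide the fixed multiple.

Let $L$ be one of these line bundles, and let $\cX=x^*\overline{\cX}$. This scheme is log smooth over $\O_K$, hence log regular, and its log structure $M$ is trivial exactly on the generic fiber $j\colon X_x\to\cX$. By Kato, $M^{\rm gp}=j_*\mathbf{G}_m$, and the local divisor class groups of $\cX$ are generated by boundary components \cite[section 11]{Kato}. Thus $R^1j_*\mathbf{G}_m=0$, and $L$ is given by a cocycle $g_{ab}$ in $M^{\rm gp}$ on an \'etale cover of $\cX$.

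Lift each $g_{ab}$ to a section $\widetilde{g}_{ab}$ on the $p$-adic formal scheme $\cX_P$ obtained by pulling back along $\widetilde{x}$. The coboundary $\partial\widetilde{g}$ is congruent to 1 modulo the divided power ideal, so it has a logarithm. With the usual signs, $(d\log\widetilde{g},\log\partial\widetilde{g})$ is a \v{C}ech 2-cocycle in the log de Rham complex of $\cX_P$ over $\O_0$. This is the crystalline Chern class of $L$. Its image in the log de Rham cohomology relative to $P$ comes from an absolute class, and so it is killed by the Gauss-Manin connection. At $t=\pi$ it is the de Rham class $c_1(L)$, which lies in $F^1(x)$. Projecting to the summand $\cW$ gives the required sections.

The last statement holds because $Q$ is perfect on $F^1/F^2$, which has rank $h$.
\end{proof}

Let $B^+\subset\overline{B}$ be the complement of those boundary components around which $W$ has nontrivial monodromy, and define $\cB^+$ in the same way. The variation $W$ extends to $B^+$ \cite{Schmid}, and its connection has no poles on $\cB^+$. By purity of the branch locus, $W_l$ extends to a lisse sheaf on $\cB^+[1/l]$. The next lemma is an analogue of the integrality of singular moduli.

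\begin{lemma}
\label{integral}
The point $\overline{x}$ lies in $\cB^+$.
\end{lemma}

\begin{proof}
Let $Z$ be a connected open stratum of the boundary, and let $\nu_i$, for $i\in I$, be the residues of the connection along $Z$. At a complex point they are, up to a common factor, simultaneously conjugate to the logarithms of the local monodromies. So their linear relations are defined over $\Q$ and are constant on $Z$. Let $\Lambda$ be the torsion-free quotient of $\Z^I$ by these relations.

The $\nu_i$ have type $(-1,-1)$ for the Deligne splitting of the limit mixed Hodge structure \cite{Schmid, CK}. So no nonzero complex linear combination of them preserves $F$. That is,
\begin{equation}
\label{residues}
\Lambda\otimes\O_Z\longrightarrow\End(\cW)/F^0\End(\cW)
\end{equation}
is injective on each fiber. There are finitely many strata. After enlarging $S$, the same holds on the integral models of all of them.

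Take $Z$ to be the stratum containing $\overline{x}$, and suppose that some $\nu_i$ is nonzero. Then $\sum a_i\nu_i\neq0$, since all positive combinations of the $\nu_i$ have the same weight filtration \cite{CK}. Write this element of $\Lambda$ as $p^s\nu$, with $\nu\notin p\Lambda$. The residue of $\widetilde{x}^*\cW$ at $t=0$ is $p^s\nu$, and it kills the constant term of each flat section. Therefore $\nu\gamma_j(0)=0$ for all $j$.

Now work in the fiber at $\overline{x}$. The reductions of $\gamma_j(0)$ and $\gamma_j(\pi)$ agree, and they span a nondegenerate subspace $N$ with $F^1=F^2\oplus N$. The operator $\nu$ kills $N$ and is skew for $Q$, so its image is orthogonal to $N$. By Griffiths transversality,
$$\nu F^2\subset F^1\cap N^{\perp}=F^2.$$
Thus $\nu$ preserves the filtration modulo $p$. This contradicts the injectivity of \eqref{residues}.
\end{proof}

The next construction is in characteristic zero and does not depend on $x$. Let $Y=B^+\times B^+$, with diagonal $\Delta$. Let $R$ be the connected component of $\Iso(W|_{B^+})$ which contains the identity maps over $\Delta$. Every isometry in $R$ respects the trivialization of $W/3W$. So $R\to Y$ is injective, and we identify $R$ with a closed subset of $Y$. It is not all of $Y$, because the period map is not constant. The tautological isometry $u$ extends to a flat isometry between the two pullbacks of $\cW$ on an analytic neighborhood of $R$. Since the connection has regular singularities, $u$ is algebraic on any smooth variety mapping to $R$.

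Both $R$ and $u$ are defined over $k$, by an argument of Voisin \cite{Voisin}. Namely, a conjugate of $(R,u)$ under $\Aut(\C/k)$ is a connected variety containing $\Delta$, with a flat filtered isometry which is the identity on $\Delta$. This isometry is integral by parallel transport, and so the conjugate is contained in $(R,u)$. In the same way, $u\otimes\Z_3$ is a map of \'etale sheaves defined over $k$, since its Galois conjugates agree with it on $\Delta$.

Use subscripts 1 and 2 for the two pullbacks to $Y$. Near $R$, consider the pairing
$$A\colon F^2_1\otimes F^1_2\to\O,\qquad A(v,w)=Q(uv,w),$$
and let $\alpha$ be its restriction to $F^2_1\otimes F^2_2$. The entries of $A$ generate the ideal $J$ of the locus where $u$ preserves the Hodge filtration. This locus has support $R$. The following lemma says that short chords of the period image are almost horizontal, even near its singular points.

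\begin{lemma}
\label{chords}
There is a proper morphism $\mu\colon Y'\to Y$ over $k$, with $Y'$ smooth, which is an isomorphism outside $R$ and has the following properties. The set $E=\mu^{-1}(R)$ is a divisor with simple normal crossings. The ideals of $\Delta$ and $J$ pull back to ideals of divisors supported on $E$. If we write locally $\mu^*J=(s^b)$, where $s^b=\prod s_i^{b_i}$ is a monomial in the equations of the components $E_i$, then
$$A=s^bA_0,\qquad \alpha=s^b\alpha_0,$$
where $A_0$ vanishes nowhere on $E$ and $\alpha_0$ vanishes identically on $E$.
\end{lemma}

\begin{proof}
First principalize the ideals of $R$ and $\Delta$, obtaining a divisor $E$ with ideal $I_E$. Along each smooth component of $E$, the Taylor expansion of $u$ is determined by its restriction to that component and by the connection. So $u$ modulo $I_E^r$ is algebraic and defined over $k$ for every $r$. The same follows for the ideal $J+I_E^r$.

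By Nakayama's lemma, $I_E^r\subset J$ at a point of $E$ if and only if $J+I_E^r=J+I_E^{r+1}$ there. These conditions define an increasing sequence of Zariski open sets, which cover $E$ by the Nullstellensatz. So $J=J+I_E^r$ for some $r$. Thus $J$ is algebraic over $k$, and we can principalize it as well. Then every $b_i$ is positive, and $A_0$ vanishes nowhere on $E$.

Let $v$ and $w$ be local sections of $F^2_1$ and $F^2_2$. A derivative of $\alpha(v,w)$ has the form $Q(u\nabla v,w)+Q(uv,\nabla w)$. Both $\nabla v$ and $\nabla w$ lie in $F^1$, and $u$ preserves the filtration modulo $J$. So this derivative lies in $J$. It follows that
$$s_i\frac{\partial\alpha}{\partial s_i}=s^b\Big(b_i\alpha_0+s_i\frac{\partial\alpha_0}{\partial s_i}\Big)$$
is divisible by $s_is^b$. Hence $\alpha_0$ vanishes on $E_i$.
\end{proof}

The restriction $A_0|_E$ is an algebraic section of a vector bundle on $E$. Enlarge $S$ so that the following extend over $\O_k[1/S]$: the proper map $\mu$; the divisor $E$, with relative simple normal crossings; the description of $\mu^{-1}(\Delta)$ as a divisor supported on $E$; and the section $A_0|_E$, without zeros. Enlarge $c$ so that $p>2e+1$ and $p>2|b|$ for all the monomials $s^b$, where $|b|=\sum b_i$.

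\begin{proof}[Proof of Theorem \ref{ram}]
Let $x'=\sigma x=\widetilde{x}(\sigma\pi)$. By Lemma \ref{integral}, $x$ and $x'$ are $\O_K$-points of $\cB^+$ with the same reduction. A formal solution of an integrable connection over $\O_0$, with integral initial value, has its coefficients of degree $j$ in $(1/j!)\O_0$. Since $e<p-1$, such solutions converge on the polydisc $|t_i|\leq|\pi|$. So there is a parallel transport isometry $\varepsilon$ between the fibers of $\cW$ at any two points of that polydisc.

We first show that $(x,x')\in R$. Suppose not. Then $(x,x')$ lifts to an $\O_K$-point $z$ of the model of $Y'$, whose generic point is not in $E$. Its reduction $\overline{z}$ lies over the diagonal, and hence on a component $E_1$ of $\mu^{-1}(\Delta)$. Choose formal coordinates $s_i$ over $\O_0$ at $\overline{z}$ which include equations for the components of $E$ through $\overline{z}$.

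The pullback of $\varepsilon$ to the polydisc $|s_i|\leq|\pi|$ is flat. It is the identity at $s=0$, which is a point of $E_1$. So its Taylor series is that of $u$. We can therefore compute $A=s^bA_0$ using $\varepsilon$, and the coefficients of $A_0$ of degree $j$ lie in $(1/(j+|b|)!)\O_0$. For $j\geq1$ we have
$$v_p\big((j+|b|)!\big)<j/e.$$
Indeed, the left side is zero if $j+|b|<p$, and otherwise it is at most $2j/(p-1)$. So $A_0(z)\equiv A_0(0)$ modulo $\pi$. By Lemma \ref{chords}, the entries of $A(z)$ generate the nonzero ideal $s^b(z)\O_K$, while those of $\alpha(z)$ lie in $\pi s^b(z)\O_K$.

On the other hand, flatness of the sections $\gamma_j$ gives
$$\varepsilon(\gamma_j(\pi))=\gamma_j(\sigma\pi)=\sigma(\gamma_j(\pi)).$$
By Lemma \ref{chern}, these vectors span a complement to $F^2(x')$ in the lattice $F^1(x')$. They are orthogonal to $\varepsilon F^2(x)$, because $\gamma_j(\pi)\in F^1(x)$. So the entries of $A(z)$ and of $\alpha(z)$ generate the same ideal. This is a contradiction.

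Thus $u$ gives a Hodge isometry $W_x\to W_{x'}$. It remains to compare it with $\sigma$. Lift $(x,x')$ to a point $z$ of the model of $E$, over the ring of integers of a finite extension of $K$. The map of lisse sheaves $u\otimes\Z_3$ extends to the model of each $E_i$, since that model is normal. These extensions agree on the intersections, which are smooth over $\O_k[1/S]$. As before, $\overline{z}$ lies on a component over the diagonal, where $u$ is the identity. So $u\otimes\Z_3$ at $(x,x')$ is the composite of the specialization isomorphisms
$$W_{3,x}\cong W_{3,\overline{x}}\cong W_{3,x'}.$$
This composite is also the action of the inertia element $\sigma$.
\end{proof}

\section{Galois orbits}

The next lemma combines Faltings's argument from the proof of the Shafarevich conjecture \cite[proof of Satz 5]{Faltings} with the effective Chebotarev theorem.

\begin{lemma}
\label{cheb}
Let $k_0$ be a number field of degree $d_0$. Let $\Sigma$ be a finite set of prime numbers containing 3, with product $M$. Let $\rho\colon G_{k_0}\to GL(r,\Z_3)$ be continuous and unramified outside $\Sigma$. Let $\chi$ be a conjugation-invariant polynomial in the matrix entries which is not identically zero on the image of $\rho$. Then there is a prime $\fp$ of $k_0$, not above $\Sigma$, such that
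$$\chi(\rho(\Frob_{\fp}))\neq0,\qquad N\fp\leq c(d_0\log M)^{\kappa}.$$
Here $c$ and $\kappa$ depend only on $r$ and the degree of $\chi$.
\end{lemma}

\begin{proof}
Let $\mathcal{A}$ be the $\Z_3$-algebra spanned by the image of $G_{k_0}$ under $\bigoplus_{j\leq\deg\chi}\rho^{\otimes j}$. It has bounded rank, and $\chi\circ\rho$ extends to a linear function on it. The homomorphism $G_{k_0}\to(\mathcal{A}/3\mathcal{A})^*$ cuts out a Galois extension $L/k_0$ of bounded degree, unramified outside $\Sigma$. Any subset of $G_{k_0}$ that maps onto $G=\Gal(L/k_0)$ spans $\mathcal{A}$, by Nakayama's lemma. So it suffices to represent every conjugacy class $\mathcal{C}$ of $G$ by a small prime outside $\Sigma$.

By \cite[Proposition 6]{Serre},
$$\log|\disc L|\leq[L:\Q]\big(\log M+|\Sigma|\log[L:\Q]\big)\leq c(d_0\log M)^2.$$
Fix a smooth function $w\geq0$ supported in $[1,2]$, with integral 1. As in Lagarias-Odlyzko \cite{LO}, the Dirichlet series which counts prime powers with Frobenius in $\mathcal{C}$ is a bounded linear combination of logarithmic derivatives of Hecke $L$-functions whose product is $\zeta_L$. These have $O(\log|\disc L|+[L:\Q]\log(|y|+2))$ nontrivial zeros with imaginary part in $[y,y+1]$. The Mellin transform of $w$ decays rapidly. So the explicit formula and Theorem \ref{zeta} give, for $t\geq2$,
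$$\sum_{\substack{\fp\nmid M\\ \Frob_{\fp}\in\mathcal{C}}}(\log N\fp)\,w(N\fp/t)
=\frac{|\mathcal{C}|}{|G|}\,t+O\big(t^{\theta}(d_0\log M)^2\big)+O\big(d_0(t^{1/2}+|\Sigma|)\log t\big).$$
The last term accounts for higher prime powers and for the primes above $\Sigma$. The right side is positive when $t=c(d_0\log M)^{3/(1-\theta)}$ with $c$ large.
\end{proof}

\begin{theorem}
\label{orbits}
For any model, every maximal point $x$ of $B^{\circ}$ is algebraic, and
$$m(x)\leq c[k(x):k]^{\kappa}.$$
\end{theorem}

\begin{proof}
On a locus where $C_x$ is constant, $F^2$ stays inside $\ker(C_x+1)$, and so it is constant by transversality. Such loci are discrete in $B^{\circ}$. So the maximal points of $B^{\circ}$ form a countable set. This set is stable under $\Aut(\C/k)$, and hence consists of algebraic points.

Let $d=[k(x):k]$ and $m=m(x)$. Let $\Sigma$ consist of the primes which divide $m$ or are at most $cd$, with $c$ large. Their product $M$ satisfies $\log M\leq\log m+O(d)$. Let $\mathcal{I}\subset G_k$ be the closed normal subgroup generated by the inertia groups outside $\Sigma$. Theorem \ref{ram} applies to every conjugate of $x$, and there are only finitely many Hodge isometries among these conjugates. So for every $\sigma\in\mathcal{I}$, the map $W_{3,x}\to W_{3,\sigma x}$ is induced by a Hodge isometry.

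This has two consequences. First, the orbit $\mathcal{I}x$ has at most $c_1$ elements, with $c_1$ independent of $x$, because $\Iso(W|_{B^{\circ}})$ is an algebraic variety which is quasi-finite over the first factor $B^{\circ}$. So the field $k_0=k(x)\cap\Qbar^{\mathcal{I}}$ satisfies $[k(x):k_0]\leq c_1$. Second, $\mathcal{I}\cap G_{k(x)}$ acts by Hodge isometries which are trivial modulo 3, and so it acts trivially. Since
$$G_{k(x)}/(\mathcal{I}\cap G_{k(x)})=G_{k_0}/\mathcal{I},$$
the action on $T_x\otimes\Z_3$ extends to a representation $\rho$ of $G_{k_0}$ which is unramified outside $\Sigma$.

The classes in $N_x$ account for all $h$ Hodge-Tate weights of $W_{3,x}$ equal to zero. So the Sen operator of $\rho$ has eigenvalues $\pm1$. This operator lies in the $\C_3$-span of the Lie algebra of the image of $\rho$ \cite[Theorem 1]{Sen}. The Lie algebra therefore contains an invertible matrix. Exponentiating a small multiple of it, we find that $\chi(g)=\det(1-g^{c_1!})$ is not identically zero on the image.

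Take a prime $\fp$ as in Lemma \ref{cheb}, with residue characteristic $p$. Take a prime of $k(x)$ above it, of norm $q$, and a geometric Frobenius element $\varphi\in G_{k(x)}$ at that prime. The residue degree over $\fp$ is at most $c_1$. So 1 is not an eigenvalue of $\rho(\varphi)$, and
\begin{equation}
\label{small}
q\leq c\big(d(d+\log m)\big)^{\kappa}.
\end{equation}

By Lemma \ref{integral}, $x$ reduces at this prime to a point of $\cB^+$. We can assume that the open set in (iii) is dense in every fiber over $\O_k[1/S]$. Choose a smooth curve in characteristic $p$ which passes through the reduction of $x$ and meets that open set. On a curve, independence of $l$ and purity extend from a dense open subset to all points where the sheaves are lisse \cite[Th\'eor\`eme 9.8]{DeligneC}, \cite[1.8.10]{WeilII}. So the characteristic polynomial of $\varphi$ on $W_{l,x}$ is rational and independent of $l\neq p$, and its roots have absolute value 1. Since $\varphi$ fixes $N_x$, the number
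$$\delta=\det(1-\varphi\mid T_x\otimes\Q_l)$$
is rational, independent of $l\neq p$, and nonzero, with $|\delta|\leq2^{2n}$. The eigenvalues of $\varphi$ on untwisted cohomology are algebraic integers, even at a prime of bad reduction \cite[Proposition A]{Ochiai}. So $q^{2n}\delta$ is a nonzero integer.

Let $l$ be a prime dividing $m$; then $l\neq p$. Let $T=T_x\otimes\Z_l$, and let $T'$ be the orthogonal projection of $W_{l,x}$ to $T\otimes\Q_l$. The order of $T'/T$ is the $l$-part of $m$. Because $\varphi$ fixes $N_x$, we have
$$(1-\varphi)T'=(1-\varphi)W_{l,x}\subset T.$$
So $[T':T]$ divides $\delta$ in $\Z_l$. Therefore $m$ divides $q^{2n}\delta$, and $m\leq(2q)^{2n}$. With \eqref{small}, this gives $m\leq c(d(d+\log m))^{\kappa}$, and the theorem follows.
\end{proof}

\section{Counting maximal points}
\label{counting}

In this section, $U$ is a variation on $B$ whose period map $\Phi$ is an immersion. For an irreducible subvariety $Z\subset B$, write $\h_Z$ and $D_Z\subset\check D_Z$ for the objects attached to the pullback of $U$ to a resolution of $Z$. We say that $Z$ is of Shimura type if this pullback is. Equivalently, $\dim Z=\dim D_Z$.

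We use the Ax-Schanuel theorem of Bakker and Tsimerman in the following form \cite[Theorem 1.1]{BT}.

\begin{theorem}
\label{as}
Let $A$ be an irreducible complex analytic germ in $B$, with Zariski closure $Z$. If $\Phi(A)$ is contained in an algebraic subset $\Omega$ of $\check D_Z$, then
$$\dim Z-\dim A\geq\dim D_Z-\dim\Omega.$$
\end{theorem}

``Definable'' refers to the o-minimal structure $\R_{\rm an,exp}$. By Bakker-Klingler-Tsimerman, $B$ is covered by finitely many simply connected definable open sets $B_i$ on which $\Phi$ is definable in a flat frame. Moreover, at each point of $B_i$ the Hodge form is reduced with respect to one of finitely many flat rational bases \cite[Theorem 1.5 and its proof]{BKT}. What we need from reducedness is that the product of the squared lengths of the basis vectors is at most a constant times the determinant of the form.

The next lemma is a case of the geometric Andr\'e-Oort theorem; compare \cite{Chen, BKU}. We give a proof, following Ullmo's argument for Shimura varieties \cite{Ullmo}.

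\begin{lemma}
\label{geometric}
Suppose that $\h$ is $\Q$-simple and $\h^{-2}\neq0$. Then the positive-dimensional subvarieties of Shimura type are all contained in one Zariski closed subset $B^{\rm sp}\neq B$.
\end{lemma}

\begin{proof}
Consider pairs $(x,\fl)$, where $x\in B_i$ and $\fl$ is a nonzero semisimple subalgebra of $\h_{\R}$. Call such a pair {\it admissible} if $\fl$ is a real sub-Hodge structure at $x$, $\fl^{\pm2}=0$, the subspaces $\fl^{\pm1}$ generate $\fl_{\C}$, and the germ of the $\fl$-orbit of $\Phi(x)$ is contained in the image of the germ $(B,x)$. These conditions are definable. The orbit germ is open in a complex algebraic variety, with tangent space $\fl^{-1}$.

Let $Z$ be a positive-dimensional subvariety of Shimura type through $x$. For dimension reasons, $\Phi$ maps each branch of $Z$ at $x$ onto a germ of $D_Z$. So the sum $\fl_Z$ of the noncompact factors of $\h_{Z,\R}$, transported along that branch, gives an admissible pair.

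Conversely, let $(x,\fl)$ be admissible, with $\fl$ maximal under inclusion for this $x$. Let $A$ be the inverse image of the orbit germ, with Zariski closure $Z$. Theorem \ref{as} shows that $\dim Z\geq\dim D_Z$, so $Z$ is of Shimura type. For a branch of $Z$ containing $A$, we have $\fl^{-1}\subset\fl_Z^{-1}$. Hence $\fl\subset\fl_Z$, and so $\fl=\fl_Z$. There are only countably many rational subalgebras $\h_Z$. So the maximal subalgebras $\fl$, as $x$ varies, form a countable definable set. That set is finite. Each $\fl_Z$ determines $\h_Z$, as the smallest rational subalgebra containing it.

Thus there are finitely many nonzero rational subalgebras $\h'$ such that, at every point of a positive-dimensional subvariety of Shimura type, one of them is a sub-Hodge structure. None of them equals $\h$, because $\h^{-2}\neq0$. The locus where some monodromy translate of $\h'$ is a sub-Hodge structure is Zariski closed \cite{CDK}. If it were all of $B$, then a translate of $\h'$ would be normalized by the generic Mumford-Tate group, and so would be an ideal of $\h$. That is impossible.
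\end{proof}

\begin{lemma}
\label{count}
Under the same hypotheses, for every $\epsilon>0$, the number of maximal points $x\notin B^{\rm sp}$ with $m_U(x)\leq t$ is $O(t^{\epsilon})$.
\end{lemma}

\begin{proof}
Let $x\in B_i$ be maximal, with $m=m_U(x)$. The matrix $mC_x$ is integral. The Hodge form is $\pm Q(v,C_xw)$, and its determinant is constant. The vectors of a reduced basis have squared lengths at least $1/(cm)$, and the product of these is bounded. So each is at most $cm^{\kappa}$. Hence the rational matrix $C_x$ has height at most $cm^{\kappa}$ in the flat frame on $B_i$.

Suppose that the lemma fails. Apply the Pila-Wilkie theorem, in the form given by Habegger and Pila, to the definable set of pairs $(C_x,x)$ with $x\in B_i$ \cite[Corollary 7.2]{HP}. For some $i$, it gives a nonconstant continuous path $\beta\colon[0,1]\to B_i$, real analytic on $(0,1)$, such that $\beta(0)\notin B^{\rm sp}$ and $C(s)=C_{\beta(s)}$ is semialgebraic in $s$. The Zariski closure $Z$ of this path is irreducible and of positive dimension. We will show that it is of Shimura type, contradicting Lemma \ref{geometric}.

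Choose $s_0\in(0,1)$ such that $\beta'(s_0)\neq0$ and $Z$ is smooth at $\beta(s_0)$. Extend $\beta(s)$ and $C(s)$ holomorphically to complex $s$ near $s_0$. Then $\beta$ traces out a curve germ $A$ with Zariski closure $Z$, and $C(s)$ stays in an algebraic curve $\Gamma$ of matrices. The identity $(C(s)+1)F^2(\beta(s))=0$ continues to hold. So the pairs $(C(s),\Phi(\beta(s)))$ lie in the algebraic set
$$\{(C,F)\in\Gamma\times\check D_Z:(C+1)F^2=0\}.$$

Consider the fiber of this set over $C(s_0)$, at the point $\Phi(\beta(s_0))$. A tangent vector $\xi\in\h_Z^{-1}\oplus\h_Z^{-2}$ to the fiber satisfies $(C(s_0)+1)\xi F^2=0$. So its component in $\h_Z^{-1}$ kills $F^2$, and is zero by skew-symmetry. The fiber thus has local dimension at most $\dim\h_Z^{-2}$. It follows that $\Phi(A)$ lies in an algebraic set of dimension at most $1+\dim\h_Z^{-2}$. Theorem \ref{as} gives $\dim Z\geq\dim\h_Z^{-1}$. Since $\Phi$ is an immersion, Lemma \ref{horizontal} shows that $Z$ is of Shimura type.
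\end{proof}

\section{Varieties with maximal Picard number}

\begin{lemma}
\label{split}
Let $x$ be a maximal point of a variation $V$.

(a) If $\s$ is a $\Q$-simple ideal of $\h$ with $\s^{-2}\neq0$, then the other $\Q$-simple ideals annihilate $\s V_x$.

(b) If $\h^{-2}=0$, then the $\Q$-Hodge structure $\h V_x$ is of CM type.
\end{lemma}

\begin{proof}
Let $\s'$ be any $\Q$-simple ideal of $\h$. The nonzero subspace $\s'^{-1}\oplus\s'^{1}$ is defined over $\Q$, because it is an eigenspace for conjugation by $C_x$. So it generates $\s'_{\C}$ as an ideal. Each simple factor of $\s'_{\C}$ is graded, and its parts of degrees $1$ and $-1$ are dual. Hence $\s'^{-1}$ alone generates $\s'_{\C}$ as an ideal.

For (a), let $\s'\neq\s$. If $\xi\in\s^{-2}$ and $\xi'\in\s'^{-1}$, then $\xi\xi'=0$ in $\End(V_{x,\C})$, since this product lowers the Hodge degree by 3. The two ideals commute, so we can conjugate $\xi$ and $\xi'$ independently. This shows that the rational ideal $\{\xi\in\s:\xi\s'=0\}$ is nonzero. It is therefore all of $\s$.

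For (b), let $\fm$ be the Lie algebra of the Mumford-Tate group of $V_x$. It commutes with the Hodge endomorphism $C_x$, and so $\fm^{\pm1}=0$. It normalizes the semisimple algebra $\h$. So it lies in the direct sum of $\h$ and the centralizer of $\h$, both of which are sub-Hodge structures. Thus $\fm^{-2}$ centralizes $\h$. It kills $\h^{-1}V_x$ for degree reasons, and hence it kills $\h V_x$, by the first paragraph. The same holds for $\fm^2$, by complex conjugation. So the Mumford-Tate Lie algebra of $\h V_x$ has type $(0,0)$. As in \cite[Corollary 4.2]{Totaro}, this means that the Mumford-Tate group is commutative.
\end{proof}

\begin{theorem}
\label{ao}
Let $X\to B$ be a family over a smooth connected quasi-projective complex variety, with transcendental part $V$. The following are equivalent.

(1) The fibers with maximal Picard number are Zariski dense in $B$.

(2) They are dense in the analytic topology.

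(3) There is at least one such fiber, and $V$ is of Shimura type.
\end{theorem}

\begin{proof}
We are free to pass to finite \'etale covers. So we can assume that the cohomology has level 3 and that the monodromy lies in $H(\R)^+$. Assume (1). The main step is to show that $\h^{-2}=0$.

Suppose first that the family is defined over $\Qbar$, and that some $\Q$-simple ideal $\s$ has $\s^{-2}\neq0$. Let $U=V\cap\s V$. By Lemma \ref{split}(a), its monodromy Lie algebra is $\s$. The projector onto $U$ is a central idempotent in the algebra of flat endomorphisms of the de Rham bundle of $V$. That algebra is finite-dimensional and defined over $\Qbar$, so the projector is defined over $\Qbar$ as well.

Lemma \ref{reduce} now gives a model $(B',B'^{\circ},W)$ over a number field $k$. The maximal points for $W$ are Zariski dense in it. On $B'^{\circ}$, the variation $U\subset W$ has immersive period map and monodromy Lie algebra $\s$. The algebraic points of the exceptional set of Lemma \ref{geometric}, together with their conjugates, lie in a proper closed subset $Z$ defined over $k$.

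Let $x\in B'^{\circ}-Z$ be maximal for $W$, with $m=m_W(x)$. By Theorem \ref{orbits}, $x$ is algebraic and has at least $(m/c)^{1/\kappa}$ conjugates. They all lie outside $Z$ and are maximal for $U$, with $m_U$ bounded by a fixed polynomial in $m$. By Lemma \ref{count}, their number is $O(m^{\epsilon})$ for every $\epsilon>0$. So $m$ is bounded. By Lemma \ref{count} again, there are only finitely many such points $x$. This contradicts their density.

A general complex family is the fiber of a larger family over $\Qbar$, at a complex point lying over the generic point of the parameter space. The Zariski closure of the maximal points of the larger family is stable under $\Aut(\C/\Qbar)$ and contains $B$, so it is the whole base. The Lie algebra $\h$ is a sub-Hodge structure of the monodromy Lie algebra of the larger family. So $\h^{-2}=0$ in general.

It follows that $(H^{\rm ad},D)$ is a connected Shimura datum. After a further finite cover, the period map is an algebraic morphism from $B$ to an associated connected Shimura variety \cite{Borel}. Maximal points go to special points, by Lemma \ref{split}(b). The Andr\'e-Oort theorem says that an irreducible subvariety with a Zariski dense set of special points is special \cite{PST}. So the closure of the image of $B$ is special. Its monodromy is Zariski dense in $H^{\rm ad}$, so it is the whole Shimura variety. This proves (3).

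Assume (3). The translates of one maximal point of $D$ under $H(\Q)\cap H(\R)^+$ are maximal, and they are dense in $D$ by real approximation. The period map is a submersion on a dense open subset of $B$. This gives (2), which implies (1).
\end{proof}

\begin{corollary}
For $d\geq5$, the surfaces with maximal Picard number are not Zariski dense among the smooth surfaces of degree $d$ in $\P^3$.
\end{corollary}

\begin{proof}
Here $H$ is the special orthogonal group of the primitive cohomology \cite{BeauvilleM}. So $\h^{-2}\cong\Lambda^2H^{0,2}$, which is nonzero.
\end{proof}

\begin{theorem}
\label{cm}
Fix $n$. Up to isomorphism, only finitely many simple $\Q$-Hodge structures which are not of CM type occur in $H^2(X,\Q)$, as $X$ runs over all smooth complex projective surfaces with maximal Picard number and $p_g(X)=n$. The same holds as $X$ runs over the fibers with maximal Picard number in a family of any dimension, over a complex base of finite type.
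\end{theorem}

\begin{proof}
We begin with the second statement. By noetherian induction, the maximal points are covered by finitely many smooth connected locally closed subvarieties, in each of which they are Zariski dense. On each of these, $\h^{-2}=0$, by the first part of the proof of Theorem \ref{ao}. Write
$$V_{x,\Q}=(V_{x,\Q})^H\oplus\h V_x.$$
The first summand is independent of $x$, by the theorem of the fixed part. The second is of CM type at every maximal point, by Lemma \ref{split}(b). So the simple summands which are not of CM type all occur in finitely many fixed Hodge structures.

For the first statement, we can assume that $n\geq2$, since Hodge structures of type $(1,0,1)$ are of CM type. The transcendental part of $H^2$ is a birational invariant, so we can take $X$ to be minimal. Then $X$ is of general type or elliptic.

If $X$ is of general type, then $\chi(\O_X)\leq n+1$ and $K_X^2\leq9\chi(\O_X)$. Such surfaces lie in finitely many families \cite{Gieseker}.

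If $X$ is elliptic over a curve $C$, let $X'$ be its Jacobian surface. A multisection gives a dominant rational map $X\dashrightarrow X'$. Both surfaces have geometric genus $h^0(K_C\otimes L)$, where $L$ is the fundamental line bundle, which has nonnegative degree \cite[Chapter I]{FM}. So they have isomorphic transcendental $\Q$-Hodge structures, and $X'$ also has maximal Picard number. By Riemann-Roch, the genus of $C$ and the degree of $L$ are at most $n+1$. The Weierstrass models of the surfaces $X'$ therefore form a bounded set. After stratifying the parameter space and passing to covers, we can resolve them in finitely many smooth families. In both cases the second statement applies.
\end{proof}

\begin{theorem}
\label{shaf}
Let $X\to B$ be a polarized family over a variety defined over a number field $k$. There are constants $c$ and $\kappa$ such that, for every $x\in B(\Qbar)$ for which $X_x$ has maximal Picard number,
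$$|\disc T_x|\leq c[k(x):k]^{\kappa}.$$
In particular, such points of bounded degree give only finitely many polarized integral Hodge structures $T_x$.
\end{theorem}

\begin{proof}
By noetherian induction, it suffices to prove the inequality on a dense open subset of each component of $B$. We can extend $k$ and pass to a cover of level 3. If the period map is constant, there is nothing to prove. Otherwise, apply Lemma \ref{reduce} with $U=V$. A point $x'$ of the model lying above $g(x)$ has degree at most $c[k(x):k]$, and $W_{x'}\cong V_x$ as integral Hodge structures. The index $m$ does not depend on the polarization, and $|\disc T_x|\leq m(x)^2|\disc V|$. So Theorem \ref{orbits} gives the inequality.

If $m(x)\leq t$, then $t!\,C_x$ is an integral Hodge class of bounded norm in $\End(V_x)$. The locus of such classes has finitely many connected components \cite{CDK}. On a component where the class is $t!$ times the Weil operator at one point, it is so at every point. The Hodge structure is then constant along that component, by transversality.
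\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AK} D. Abramovich and K. Karu. Weak semistable reduction in characteristic 0. {\it Invent. Math.} {\bf 139} (2000).

\bibitem{Andre} Y. Andr\'e. Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part. {\it Compositio Math.} {\bf 82} (1992).

\bibitem{BKT} B. Bakker, B. Klingler, and J. Tsimerman. Tame topology of arithmetic quotients and algebraicity of Hodge loci. {\it J. Amer. Math. Soc.} {\bf 33} (2020); erratum, {\bf 36} (2023).

\bibitem{BT} B. Bakker and J. Tsimerman. The Ax-Schanuel conjecture for variations of Hodge structures. {\it Invent. Math.} {\bf 217} (2019).

\bibitem{BKU} G. Baldi, B. Klingler, and E. Ullmo. On the distribution of the Hodge locus. {\it Invent. Math.} {\bf 235} (2024).

\bibitem{BKUNL} G. Baldi, B. Klingler, and E. Ullmo. Non-density of the exceptional components of the Noether-Lefschetz locus. arXiv:2312.11246.

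\bibitem{BeauvilleM} A. Beauville. Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes. Lecture Notes in Math. 1194, Springer (1986).

\bibitem{Beauville} A. Beauville. Some surfaces with maximal Picard number. {\it J. \'Ec. polytech. Math.} {\bf 1} (2014).

\bibitem{BO} P. Berthelot and A. Ogus. $F$-isocrystals and de Rham cohomology I. {\it Invent. Math.} {\bf 72} (1983).

\bibitem{Borel} A. Borel. Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem. {\it J. Diff. Geom.} {\bf 6} (1972).

\bibitem{CDK} E. Cattani, P. Deligne, and A. Kaplan. On the locus of Hodge classes. {\it J. Amer. Math. Soc.} {\bf 8} (1995).

\bibitem{CK} E. Cattani and A. Kaplan. Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure. {\it Invent. Math.} {\bf 67} (1982).

\bibitem{Chen} J. Chen. On the geometric Andr\'e-Oort conjecture for variations of Hodge structures. arXiv:2010.09643.

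\bibitem{CT} Cureton and Thorner. Preprint (2026), Theorem 1.1 and Corollary 1.2, as quoted in the introduction to \cite{Liu}.

\bibitem{HodgeII} P. Deligne. Th\'eorie de Hodge II. {\it Publ. Math. IHES} {\bf 40} (1971).

\bibitem{DeligneC} P. Deligne. Les constantes des \'equations fonctionnelles des fonctions $L$. Lecture Notes in Math. 349, Springer (1973).

\bibitem{WeilII} P. Deligne. La conjecture de Weil II. {\it Publ. Math. IHES} {\bf 52} (1980).

\bibitem{Edixhoven} B. Edixhoven. Special points on the product of two modular curves. {\it Compositio Math.} {\bf 114} (1998).

\bibitem{Faltings} G. Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. {\it Invent. Math.} {\bf 73} (1983).

\bibitem{FM} R. Friedman and J. Morgan. {\it Smooth four-manifolds and complex surfaces.} Springer (1994).

\bibitem{Gieseker} D. Gieseker. Global moduli for surfaces of general type. {\it Invent. Math.} {\bf 43} (1977).

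\bibitem{SGA1} A. Grothendieck and M. Raynaud. {\it Rev\^etements \'etales et groupe fondamental (SGA 1).} Lecture Notes in Math. 224, Springer (1971).

\bibitem{HP} P. Habegger and J. Pila. O-minimality and certain atypical intersections. {\it Ann. Sci. ENS} {\bf 49} (2016).

\bibitem{IKN} L. Illusie, K. Kato, and C. Nakayama. Quasi-unipotent logarithmic Riemann-Hilbert correspondences. {\it J. Math. Sci. Univ. Tokyo} {\bf 12} (2005).

\bibitem{Kato} K. Kato. Toric singularities. {\it Amer. J. Math.} {\bf 116} (1994).

\bibitem{Klingler} B. Klingler. Hodge loci and atypical intersections: conjectures. arXiv:1711.09387.

\bibitem{LO} J. Lagarias and A. Odlyzko. Effective versions of the Chebotarev density theorem. {\it Algebraic number fields}, Academic Press (1977).

\bibitem{Liu} B. Liu. Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis. arXiv:2610.26835.

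\bibitem{MP} D. Maulik and B. Poonen. N\'eron-Severi groups under specialization. {\it Duke Math. J.} {\bf 161} (2012).

\bibitem{Ochiai} T. Ochiai. $l$-independence of the trace of monodromy. {\it Math. Ann.} {\bf 315} (1999).

\bibitem{OpenAI} OpenAI. The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$. Preprint (2026), github.com/openai/math.

\bibitem{OS} M. Orr and A. Skorobogatov. Finiteness theorems for K3 surfaces and abelian varieties of CM type. {\it Compositio Math.} {\bf 154} (2018).

\bibitem{PST} J. Pila, A. Shankar, and J. Tsimerman, with an appendix by H. Esnault and M. Groechenig. Canonical heights on Shimura varieties and the Andr\'e-Oort conjecture. arXiv:2109.08788.

\bibitem{PZ} J. Pila and U. Zannier. Rational points in periodic analytic sets and the Manin-Mumford conjecture. {\it Rend. Lincei Mat. Appl.} {\bf 19} (2008).

\bibitem{Schmid} W. Schmid. Variation of Hodge structure: the singularities of the period mapping. {\it Invent. Math.} {\bf 22} (1973).

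\bibitem{Sen} S. Sen. Lie algebras of Galois groups arising from Hodge-Tate modules. {\it Ann. Math.} {\bf 97} (1973).

\bibitem{Serre} J.-P. Serre. Quelques applications du th\'eor\`eme de densit\'e de Chebotarev. {\it Publ. Math. IHES} {\bf 54} (1981).

\bibitem{Shafarevich} I. Shafarevich. On the arithmetic of singular K3-surfaces. {\it Algebra and analysis (Kazan, 1994)}, de Gruyter (1996).

\bibitem{SI} T. Shioda and H. Inose. On singular K3 surfaces. {\it Complex analysis and algebraic geometry}, Iwanami Shoten (1977).

\bibitem{Totaro} B. Totaro. Hodge structures of type $(n,0,\ldots,0,n)$. arXiv:1402.3666.

\bibitem{Ullmo} E. Ullmo. Applications du th\'eor\`eme d'Ax-Lindemann hyperbolique. {\it Compositio Math.} {\bf 150} (2014).

\bibitem{Voisin} C. Voisin. Hodge loci and absolute Hodge classes. {\it Compositio Math.} {\bf 143} (2007).

\end{thebibliography}
\end{document}
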